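\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\Gamma}
\newcommand{\Range}{\operatorname{Range}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\Fol}{\text{\rm F\o l}}

\begin{document}

\title{Speed, isoperimetry and compression of finitely generated groups without regularity assumptions}
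\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to constants, all speed functions of symmetric finitely supported random walks on infinite groups, and all return probabilities and $\ell^p$-isoperimetric profiles of groups of exponential growth. This removes the regularity hypothesis from a theorem of Brieussel and Zheng and answers one of their questions. Our estimates hold for every symmetric finitely supported generating measure on the groups constructed. We also close the logarithmic compression gap: the $L_1$-compression of our amenable groups is a prescribed function up to constants, and for $1<p<\infty$ their $L_p$-compression functions are characterized by an integral test. Finally, every speed function is attained on a $3$-step solvable group.
\end{abstract}

\section{Introduction}

Each asymptotic invariant of finitely generated groups comes with an inverse problem, which asks for the functions it can realize. A complete solution consists of a list of constraints valid in all groups, together with a construction showing that there are no others. This paper gives such a solution for the speed of random walks and, among groups of exponential growth, for the return probability and the isoperimetric profiles.

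Large classes of compression functions were realized by Arzhantseva, Dru\c tu and Sapir \cite{ADS}, and large classes of speed and entropy functions by Amir and Vir\'ag \cite{AV}. Brieussel and Zheng \cite[Theorem 1.1]{BZ} treated all these quantities at once. To a function $f$ with $f(x)$ and $x/f(x)$ non-decreasing, they attach a group and a measure with speed and entropy $\sqrt n f(\sqrt n)$ and with $\ell^p$-isoperimetric profile $(f(\log v)/\log v)^p$ for $p\in[1,2]$. They compute the return probability, and show that the compression is $x/f(x)$ up to a logarithmic factor. Their hypothesis forces the speed divided by $\sqrt n$ to be essentially non-decreasing. They ask in \cite[Problem 9.2]{BZ} whether every non-decreasing subadditive function above $\sqrt n$ is a speed function.

We know of two later works that go beyond this regularity. Erschler and Zheng \cite[Theorem 1.5]{EZ1} realize $r+\tau(r)$, up to constants, as the logarithm of a F\o lner function, for non-decreasing $\tau$ bounded by a polynomial. Zheng \cite{Zh} realizes all sublinear non-decreasing subadditive functions above $n^{0.767\ldots}$ as logarithms of growth functions. She also announces there, without proof, that the entropy of simple random walk on her groups can be prescribed above $\sqrt n$.

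We now fix the terminology. Let $\Delta$ be a group with word length $|\cdot|$. A probability measure $\mu$ on $\Delta$ is \textbf{admissible} if it is symmetric and its support is finite and generates $\Delta$. Let $W_n$ be the associated random walk. The \textbf{speed} is $L_\mu(n)=\E|W_n|$, the \textbf{entropy} $H_\mu(n)$ is the Shannon entropy of $W_n$, and the \textbf{return probability} is $\mu^{*2n}(e)$. The $\ell^p$-\textbf{isoperimetric profile} is
\[
\Lambda_{p}(v)=\inf\left\{\frac{\mathcal E_{p}(\varphi)}{\|\varphi\|_p^p}:1\le|\supp\varphi|\le v\right\},\qquad
\mathcal E_{p}(\varphi)=\frac12\sum_{x,y}|\varphi(xy)-\varphi(x)|^p\mu(y).
\]
A map $\Psi$ from $\Delta$ to a Banach space $\mathfrak X$ has \textbf{compression}
\[
\rho_\Psi(x)=\inf\{\|\Psi(g)-\Psi(g')\|:|g^{-1}g'|\ge x\}.
\]
We call $(g_1,g_2)$ an $\mathfrak X$-\textbf{compression gap} if, on $[1,\infty)$, some $1$-Lipschitz map has compression at least $g_1$ and all have compression at most $g_2$. We write $f\simeq_C g$ if $g/C\le f\le Cg$. The functions are equivalent, $f\simeq g$, if this holds for some $C$. For a non-decreasing unbounded $V$, put $V^{-1}(x)=\inf\{r\ge1:V(r)\ge x\}$.

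\begin{theorem}\label{main}
There is a universal constant $C>1$ with the following property. Let $V,h:[1,\infty)\to[1,\infty]$ be any non-decreasing functions with $V(1)=1$ and $V(r)\ge r\,h(r)$. Then there is a group $\Delta$ of exponential growth with a finite symmetric generating set $T$ such that, for $\mu$ uniform on $T$:
\begin{enumerate}
\item the speed and entropy are
\[
L_\mu(n)\simeq_C H_\mu(n)\simeq_C\inf_{r\ge1}\Big\{V(r)+\sqrt n\,h(r)+\frac nr\Big\};
\]
\item for all $p\in[1,\infty)$ and $v\ge1$,
\[
\frac1{Cp\,V^{-1}(C\log v)}\le\Lambda_p(v)^{1/p}\le\frac C{V^{-1}(C^{-1}\log v)};
\]
\item the return probability satisfies $\displaystyle-\log\mu^{*2n}(e)\simeq_C\inf_{r\ge1}\Big\{V(r)+\frac n{r^2}\Big\}$.
\end{enumerate}
These estimates hold for every admissible $\mu$ on $\Delta$, with a constant depending on $\mu$. If $h=1$, then $\Delta$ is residually finite.

If $V$ is finite everywhere, then $\Delta$ is elementary amenable of asymptotic dimension one, all its admissible walks are Liouville, and
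\begin{enumerate}
\setcounter{enumi}{3}
\item $\big(C^{-1}V^{-1}(x/C),\ CV^{-1}(Cx)\big)$ is an $L_1$-compression gap of $\Delta$;
\item for $1<p<\infty$ and non-decreasing $\theta:(0,\infty)\to[0,\infty)$, there exist $c>0$ and a Lipschitz map $\Psi:\Delta\to L_p$ with $\rho_\Psi(x)\ge\theta(cx)$ for all $x\ge1$ if and only if
\[
\int_1^\infty\left(\frac{\theta(c'V(r))}{r}\right)^{\max\{p,2\}}\frac{dr}r<\infty\quad\text{for some }c'>0.
\]
\end{enumerate}
\end{theorem}

The theorem of Brieussel and Zheng corresponds to the extreme case $V(r)=rh(r)$, see Remark \ref{recover}. At the other extreme $h=1$, the function $V$ is any non-decreasing function above $r$ with $V(1)=1$. It may have long plateaus and large jumps. This case shows that the classical constraints are the only ones.

\begin{corollary}\label{complete}
Consider admissible random walks on finitely generated groups.
\begin{enumerate}
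\item[(i)] A function is equivalent to the speed of a walk on an infinite group if and only if it is equivalent to a non-decreasing subadditive function $f$ with $f(n)\ge n^{1/2}$.
\item[(ii)] A function is equivalent to $-\log\mu^{*2n}(e)$ on a group of exponential growth if and only if it is equivalent to a non-decreasing subadditive function $f$ with $f(n)\ge n^{1/3}$.
\item[(iii)] Let $p\in[1,\infty)$. A positive non-increasing function $\lambda$ on $[1,\infty)$ agrees with $\Lambda_p\circ\exp$ for a group of exponential growth, up to constant factors on the function and on the variable, if and only if $\lambda(x)\ge cx^{-p}$ for some $c>0$.
\end{enumerate}
\end{corollary}

Part (i) solves \cite[Problem 9.2]{BZ}. Part (iii) describes the logarithm of the F\o lner function up to constants. In Theorem \ref{folner} we prescribe the F\o lner function itself: it can be $e^rF(r)$ for an arbitrary non-decreasing $F$. Compared with \cite[Theorem 1.5]{EZ1}, no polynomial bound on $\log F$ is needed, although our groups are not nilpotent-by-cyclic.

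The last two statements of Theorem \ref{main} replace the logarithmic gap of \cite{BZ} by sharp results. For $V(r)=r$, the integral is the one found by Tessera \cite{Te} for trees and lamplighter groups. Since $\Delta$ is amenable in these statements, one may equally require the embeddings to be equivariant \cite[Theorem 9.1]{NP}.

The function $h$ affects only speed and entropy. So, in contrast with \cite[Theorem 1.1]{BZ}, these two can vary while the other three quantities stay fixed. Figure \ref{table} shows this for power functions.

\begin{figure}[h]
\centering
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c|c|}
\hline
$L_\mu$ and $H_\mu$ & $-\log\mu^{*2n}(e)$ & $\Lambda_p\circ\exp$ & $L_p$-compression\\
\hline
$\max\big\{\frac d{d+1},\frac{2b+1}{2b+2}\big\}$ & $\frac d{d+2}$ & $-\frac pd$ & $\frac1d$\\
\hline
\end{tabular}
\caption{\label{table}Exponents for $V(r)=r^d$ and $h(r)=r^b$, where $0\le b\le d-1$.}
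\end{figure}

Taking direct products as in Amir \cite{Am}, we obtain a set of triples of exponents with non-empty interior, as requested in \cite[Problem 9.3]{BZ}.

\begin{corollary}\label{triples}
Suppose that $\gamma>\frac13$, $\frac{2\gamma}{1+\gamma}\le\beta\le\frac{5\gamma-1}{4\gamma}$ and $\beta\le\alpha\le\frac34$. Then $(\alpha,\beta,\gamma)$ are the exponents of $L_\mu(n)$, $H_\mu(n)$ and $-\log\mu^{*2n}(e)$ for some admissible walk.
\end{corollary}

In \cite{BZ}, regular speed functions are realized on $4$-step solvable groups, and essentially all those below $n^{3/4}$ on $3$-step solvable groups. In fact three steps always suffice.

\begin{theorem}\label{solvable}
Let $f:\N\to[1,\infty)$ be non-decreasing and subadditive, with $f(n)\ge\sqrt n$. There is a finitely generated $3$-step solvable group on which every admissible walk satisfies $L_\mu\simeq H_\mu\simeq f$.
\end{theorem}

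The theorem fails with two steps, because there are only countably many finitely generated metabelian groups \cite{Ha}.

Our groups are diagonal products of lamplighter groups. The scheme is that of \cite{Br,BZ}: in each factor, two finite subgroups generating a lamp group are placed at distance $k_s$ from each other. We also take from \cite{BZ} the expanders, the test functions, and the use of embedded lamp groups as obstructions to embeddings. The factors responsible for $h$ are those of \cite{BZ}, with base $\Z$. Those responsible for $V$ have a cycle of length $2k_s$ as base, so that their contribution to the speed saturates. Finite bases already appear in \cite{Br} and in \cite{BZ2}, where they give speed functions that are diffusive along a subsequence. Finite factors are also the source of the irregular growth functions in \cite{Zh}. Bounding the speed through the diameter of a finite kernel is used in \cite{EZ2}.

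Our contribution is to obtain matching bounds at all scales and for all measures. We separate the factors by the $2$-adic valuation of the distance between two lamps. We bound the entropy from below by an argument that does not use the shape of the step distribution. For Theorem \ref{solvable}, each turn around the cycle applies an automorphism of a metabelian lamp group. The sharp compression estimates rest on ideas of Cheeger and Kleiner \cite{CK} for $L_1$, and on Markov convexity \cite{LNP} for $p>1$.

\medskip
\textbf{Organization of the paper:}
Section \ref{sec:groups} defines the groups and estimates their word length. Section \ref{sec:speed} treats speed and entropy, including Theorem \ref{solvable}. Isoperimetry and return probability are the subject of Section \ref{sec:iso}, and compression that of Section \ref{sec:comp}. Section \ref{sec:problems} lists what is left open. Appendix \ref{app} explains how to choose $V$ from a prescribed function.

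The letters $c,C$ denote positive constants that may change from line to line. In statements involving $\mu$ they may depend on $\mu$, and they are universal when $\mu$ is uniform on $T$. Elsewhere they are universal.

\section{The groups and their word metric}\label{sec:groups}

\subsection{Lamp groups}

Let $A$ and $B$ be non-trivial finite abelian groups. The derived subgroup of $\G$ is denoted $\G'$.

\begin{definition}\label{lamp}
A \textbf{lamp group of size} $\ell\in[1,\infty]$ is a group $\G$ generated by a copy of $B$ and the images of homomorphisms $\iota_i:A\to\G$, $i\in\Z$, with the following properties.
\begin{itemize}
\item[(L1)] The subgroups $\iota_i(A)$ commute. Some automorphism of $\G$ fixes $B$ pointwise and takes $\iota_i$ to $\iota_{i+1}$ for all $i$.
\item[(L2)] If $\ell<\infty$, there are integers $i_1,\dots,i_t\ge0$ with $\sum_u(1+i_u)\le C\ell$ such that every $\gamma\in\G'$ has an expression
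\[
\gamma=b^{(1)}\iota_{i_1}(a^{(1)})\cdots b^{(t)}\iota_{i_t}(a^{(t)}),\qquad a^{(u)}\in A,\ b^{(u)}\in B,
\]
where $\prod_ub^{(u)}=e$, and $\prod_{u:\,i_u=i}a^{(u)}=e$ for each $i$.
\end{itemize}
\end{definition}

\begin{example}[Expander lamps, after {\cite[Section 2]{BZ}}]\label{expander}
Take $A=\F_2^2$ and $B=\Z/3\Z$. Let $\mathcal O_j=\F_2[X]/(X^j)$ and $\mathcal O_\infty=\F_2[X]$, and put
\[
\G(j)=SL_3(\mathcal O_j)\times A\times B.
\]
Embed $a=(a',a'')\in A$ as $(e_{12}(a'+a''X),a,e)$, and let every $\iota_i$ be this embedding. Embed a generator $b$ of $B$ as $(\sigma,e,b)$, where $\sigma$ is a cyclic permutation matrix. By taking conjugates and commutators, the first coordinates generate all elementary matrices, hence the perfect group $SL_3(\mathcal O_j)$. It follows that $A\cup B$ generates $\G(j)$, and that $\G(j)'=SL_3(\mathcal O_j)$.

The group $\G(\infty)$ has Property (T), since $SL_3(\F_2[X])$ is a lattice in $SL_3(\F_2((X^{-1})))$, see \cite{BHV}. In a unitary representation, let $P_A,P_B$ be the averages over $A$ and $B$. If $\xi$ is a unit vector with $\|P_AP_B\xi\|$ close to $1$, then $P_B\xi$ is almost invariant. So there is a universal $\lambda\in(0,1)$ such that, for all $j\le\infty$,
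\begin{equation}\label{gap}
\|P_AP_B\|=\|P_BP_A\|\le\lambda\quad\text{on the orthogonal complement of the constants in }\ell^2(\G(j)).
\end{equation}
For $j=\infty$ this complement is the whole space.

The order of $SL_3(\mathcal O_j)$ is $168\cdot256^{j-1}$. Given $\ell$, we may therefore choose $\G=\G(j)$ with
\begin{equation}\label{size}
\ell/2\le\log|\G'|\le\ell/2+6.
\end{equation}
If $\ell<\infty$, then (\ref{gap}) gives $\G=(BA)^t$ as soon as $\lambda^t<1/|\G|$. Projecting to $A\times B$, we obtain (L2) with all $i_u=0$.
\end{example}

\begin{example}[Metabelian lamps]\label{metabelian}
Take $A=B=\Z/2\Z$. Let $w\ge1$ be an integer with $\ell\le2^w\le2\ell$, or $w=\infty$ if $\ell=\infty$. Consider the cube $E=\bigoplus_{\Z/w\Z}A$, where $\Z/\infty\Z$ means $\Z$. Put $\G=B\wr E=B^{(E)}\rtimes E$. The copy of $B$ is the lamp at the origin of $E$, and $\iota_i$ is the inclusion of the coordinate $i$ modulo $w$. The shift of coordinates gives (L1).

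For finite $w$, the reflected Gray code is a closed path through all vertices of $E$ which changes the coordinate $i\in\{0,\dots,w-1\}$ at most $2^{w-i}$ times. An element of $\G'$ is a lamp configuration with an even number of lit lamps, and it can be written by following this path. As $\sum_i(1+i)2^{w-i}\le8\ell$, (L2) holds.
\end{example}

\subsection{The diagonal product}

Put $k_s=2^s$ for $s\ge0$. The construction depends on a set of \textbf{active} indices $s$. To each of them we attach a lamp group $\G_s$ of size $\ell_s$ and a \textbf{period} $m_s\in\{2k_s,\infty\}$. Either all lamp groups come from Example \ref{expander} (the expander case), or they all come from Example \ref{metabelian} and all periods are finite (the metabelian case). Congruence modulo $\infty$ means equality.

Let $\mathbf K=A^{(\Z)}*B^{(\Z)}$. Write $A_x,B_x$ for the copies of $A,B$ at position $x\in\Z$, and $a_x,b_x$ for their elements, which we call letters. For $s$ active and $y\in\Z$, define a homomorphism $\pi_{s,y}:\mathbf K\to\G_s$ by
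\[
\pi_{s,y}(b_x)=b\ \text{ if }x\equiv y\bmod m_s,\qquad
\pi_{s,y}(a_x)=\iota_i(a)\ \text{ if }x=y+k_s+im_s,
\]
and by sending all other letters to $e$. When $m_s=\infty$, only $i=0$ occurs. Let $\ab:\mathbf K\to(A\times B)^{(\Z)}$ be the abelianization. The shift of positions permutes the maps $\pi_{s,y}$, so we can set
\[
K=\mathbf K\Big/\Big(\ker\ab\cap\bigcap_{s,y}\ker\pi_{s,y}\Big),\qquad
\Delta=K\rtimes\langle\tau\rangle,\qquad T=\{\tau^{\pm1}\}\cup A_0B_0,
\]
where $\tau a_x\tau^{-1}=a_{x+1}$ and $\tau b_x\tau^{-1}=b_{x+1}$. The subgroups $A_0$ and $B_0$ commute, so $T$ is symmetric. By (L1), $\pi_{s,y}$ and $\pi_{s,y+m_s}$ differ by an automorphism of $\G_s$.

The group $\Delta$ maps onto $(A\times B)\wr\Z$, so it has exponential growth. In the expander case, $\pi_{s,y}$ depends only on $y$ modulo $m_s$, and $\Delta$ is a diagonal product of $(A\times B)\wr\Z$ and the groups $\G_s\wr(\Z/m_s\Z)$. It is then residually finite if all periods are finite. In the metabelian case, $K$ is metabelian and $\Delta$ is $3$-step solvable.

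The \textbf{cursor} of $u\tau^z$, $u\in K$, is $z$. A word in $T$ moves the cursor and writes letters at its current position. Let $\Range(g)$ be the least integer $M$ such that $g$ is represented by a word whose cursor stays in $[-M,M]$. For $I\subset\Z$, let $K_I$ be the subgroup generated by the letters with positions in $I$. Finally, let
\[
N_s=\{u\in K:\ \ab(u)=e,\text{ and }\pi_{j,y}(u)=e\text{ for all active }j\ge s\text{ and all }y\}.
\]
These are normal subgroups of $\Delta$, with $\{e\}=N_0\subset N_1\subset\cdots$. For every active $j$ we have $\pi_{j,y}(N_s)\subset\G_j'$.

\begin{fact}\label{commute}
The subgroups $A_x$ and $B_{x'}$ commute modulo $N_s$, unless $x-x'$ is a non-zero multiple of $2^s$.
\end{fact}

\begin{proof}
If $\pi_{j,y}$ is non-trivial on both subgroups, then $x-x'$ is an odd multiple of $2^j$.
\end{proof}

\subsection{Estimates of the word length}

\begin{lemma}\label{local}
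If $\Range(g)\le M$, with $M$ an integer and $2M<2^s$, then $g$ is congruent modulo $N_s$ to a word of length at most $7M+1$ whose cursor stays in $[-M,M]$.
\end{lemma}

\begin{proof}
By Fact \ref{commute}, $K_{[-M,M]}$ is abelian modulo $N_s$. So it suffices to go to $-M$, sweep the interval once, and go to the final position.
\end{proof}

The next lemma changes $k_s$ lamps of one factor in parallel, without affecting the factors of higher index.

\begin{lemma}\label{write}
Let $s$ be active with $\ell_s<\infty$. Let $J$ be an interval of at most $k_s$ integers, and let $\gamma_y\in\G_s'$ for $y\in J$. There is $g\in N_{s+1}$ such that
\begin{itemize}
\item $\pi_{s,y}(g)=\gamma_y$ for $y\in J$, and $\pi_{s,y}(g)=e$ if $y$ is not congruent modulo $m_s$ to a point of $J$;
\item $|\tau^{-z}g\tau^z|\le Ck_s\ell_s$ for $z\in J$.
\end{itemize}
In the expander case, $g\in K_{J\cup(J+k_s)}$.
\end{lemma}

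\begin{proof}
Write $k=k_s$. Express each $\gamma_y$ as in (L2), with elements $a^{(y,u)}$ and $b^{(y,u)}$, and put
\[
g=\prod_{u=1}^t\Big(\prod_{y\in J}b^{(y,u)}_{y}\Big)\Big(\prod_{y\in J}a^{(y,u)}_{y+k+2ki_u}\Big).
\]
The values $\pi_{s,y}(g)$ are as stated. For $y,y'\in J$, the integer $y+k+2ki_u-y'$ is not a multiple of $2k$. So all letters of $g$ commute modulo $N_{s+1}$, and the product conditions in (L2) give $g\in N_{s+1}$. After conjugation by $\tau^{-z}$, the $u$-th factor has length at most $C(1+i_u)k$.
\end{proof}

\begin{proposition}\label{metric}
Let $M\ge2^s$ be an integer, and let $g\in N_s$ have $\Range(g)\le M$. Then
\[
|g|\le C\sum_{j<s,\ j\text{ active}}\ell_j\min\{m_j,M\}.
\]
\end{proposition}

\begin{proof}
We may assume that the sum is finite. Starting from $g_s=g$, we construct $g_j\in N_j$ for $j=s-1,\dots,0$. In the expander case we also ensure that $g_j\in K_{I_j}$, where $I_j=[-M,M+2^s-2^j]$. If $j$ is not active, put $g_j=g_{j+1}$.

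If $m_j=2k_j$, apply Lemma \ref{write} to the intervals $[-k_j,0)$ and $[0,k_j)$, with $\gamma_y=\pi_{j,y}(g_{j+1})^{-1}$. Multiplying $g_{j+1}$ by the two resulting elements gives $g_j\in N_j$. Their total length is at most $C\ell_jm_j$, and $m_j\le M$. In the expander case they lie in $K_{[-M,M]}$.

If $m_j=\infty$, we are in the expander case. For $y\notin I_{j+1}$, the element $\pi_{j,y}(g_{j+1})$ lies in $A\cap\G_j'=\{e\}$. Split $I_{j+1}$ into at most $CM/k_j$ intervals of at most $k_j$ points, and correct them from left to right with Lemma \ref{write}. The correction lies in $K_{I_j}$. Its length, including the moves between intervals, is at most $C\ell_jM$.

Since $g_0=e$, the proposition follows by adding the lengths of the corrections.
\end{proof}

\begin{lemma}\label{copy}
In the expander case, let $m_s=2k_s$. For either sign, $\pi_{s,y}$ restricts to an isomorphism from $\langle B_y,A_{y\pm k_s}\rangle$ to $\G_s$. If $\ell_s<\infty$, the subgroup $\widetilde\G_s=\langle B_0,A_{k_s}\rangle$ contains an element of length at least $k_s\ell_s/8$.
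\end{lemma}

\begin{proof}
On the free product $B_y*A_{y\pm k_s}$, each homomorphism used to define $K$ either equals $\pi_{s,y}$ or factors through $A\times B$. As $\G_s$ projects onto $A\times B$, the first claim follows.

Since $|A\cup B|=6$, some $\gamma\in\G_s$ has length $t\ge\log|\G_s|/\log6\ge\max\{2,\ell_s/4\}$ with respect to $A\cup B$. Consider a word in $T$ representing the corresponding element of $\widetilde\G_s$. Applying $\pi_{s,0}$ shows that its cursor travels at least $t-1$ times between $2k_s\Z$ and $k_s+2k_s\Z$.
\end{proof}

\subsection{Choice of parameters}\label{parameters}

Let $V,h$ be as in Theorem \ref{main}, extended by the value $1$ on $(0,1)$. We use the convention $\lfloor\infty\rfloor=\infty$.
\begin{itemize}
\item An even $s$ is active if $\lfloor\log_2V(k_s)\rfloor>\lfloor\log_2V(k_s/4)\rfloor$. Then $m_s=2k_s$ and $\ell_s=V(k_s)/k_s$.
\item An odd $s$ is active if $\lfloor\log_2h(k_s)\rfloor>\lfloor\log_2h(k_s/4)\rfloor$. Then $m_s=\infty$ and $\ell_s=h(k_s)$.
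\end{itemize}
If $h=1$, no odd index is active. The group of Theorem \ref{main} has expander lamps. The group of Theorem \ref{solvable} has $h=1$ and metabelian lamps. These parameters are in force everywhere except in Section \ref{sec:folner}.

Given $r\ge1$, consider the first even index with $k_s\ge r$. Then pass to the first even index with the same value of $\lfloor\log_2V(k_s)\rfloor$. Do likewise with $h$ and the odd indices. This shows that
\begin{align}
V(r)\ge2&\ \Longrightarrow\ \text{some active even }s\text{ has }k_s<4r\text{ and }k_s\ell_s\ge V(r)/2,\label{even}\\
h(r)\ge2&\ \Longrightarrow\ \text{some active odd }s\text{ has }k_s<4r\text{ and }\ell_s\ge h(r)/2.\label{odd}
\end{align}

\begin{corollary}\label{length}
Let $M\ge1$ be an integer and let $\Range(g)\le M$.
\begin{enumerate}
\item[(i)] If $g\in N_s$ and $2^{s-1}\le r<2^s\le M$ with $r\ge1$, then $|g|\le C(V(r)+Mh(r))$.
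\item[(ii)] In all cases, $|g|\le CV(2M)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The numbers $V(k_j)$, for $j$ even and active, lie in distinct dyadic intervals. So those with $k_j\le r$ add up to at most $4V(r)$. The same holds for $h$ and the odd indices, and (i) follows from Proposition \ref{metric}.

For (ii), take $r=2M$ and $2^{s-1}\le r<2^s$. Let $\omega$ be the word given by Lemma \ref{local}. Then $g\omega^{-1}\in N_s$ has range at most $2^s\le2r$. Apply (i) and use $rh(r)\le V(r)$.
\end{proof}

If $V$ is finite, (ii) shows that $K$ is locally finite. Then $\Delta$ is elementary amenable, and it has asymptotic dimension one by the extension theorem of \cite{DS}.

\section{Speed and entropy of random walks}\label{sec:speed}

Let $\mu$ be admissible on $\Delta$, with lamps of either kind. Put
\[
\Phi(n)=\inf_{r\ge1}\{V(r)+\sqrt n\,h(r)+n/r\}.
\]
We fix a geodesic word for each element of $\Delta$, so that each step of a walk writes a definite sequence of letters.

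\subsection{Upper bound on speed}

\begin{proposition}\label{speed-upper}
We have $L_\mu(n)\le C\Phi(n)$.
\end{proposition}

\begin{proof}
Let $R$ be the largest length in $\supp\mu$, and let $r\ge1$. If $r\le8R$, then $L_\mu(n)\le Rn\le8R^2n/r$. So assume $r>8R$, and let $2^{s-1}\le r<2^s$.

The cursor $S_j$ of $W_j$ is a martingale with increments at most $R$. Put $\sigma_0=0$, and let $\sigma_{i+1}$ be the first $j>\sigma_i$ with $|S_j-S_{\sigma_i}|\ge r/4$. These times cut the first $n$ steps into $J$ pieces. By orthogonality of martingale increments,
\[
(r/4)^2\,\E(J-1)\le\E S_n^2\le R^2n.
\]
Each piece has range less than $r/2$. Replace it by the word of Lemma \ref{local}. We obtain a word $\omega$ of length at most $CrJ$ with $W_n\omega^{-1}\in N_s$. The range of $W_n\omega^{-1}$ is at most $S_n^*+r$, where $S_n^*=\max_{j\le n}|S_j|$. Corollary \ref{length}(i), with $M=\lceil S_n^*+2r\rceil$, gives
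\[
|W_n|\le C\big(rJ+V(r)+(S_n^*+r)h(r)\big).
\]
Now take expectations, using $\E S_n^*\le2R\sqrt n$ and $r\le rh(r)\le V(r)$.
\end{proof}

\subsection{Refreshing steps}

As in \cite{AV,BZ}, the entropy is bounded from below by conditioning on the motion of the cursor. For a general measure we must also condition on most of the letters, keeping only a few of them random.

Let $\bar\mu=\frac12(\delta_e+\mu)$. Choose $t$ such that $\eta=\bar\mu^{*t}$ is positive on $T$. The measure $\eta^{*n}$ is a mixture of the $\mu^{*j}$ with $j\le tn$, and $H_\mu$ is non-decreasing and subadditive. Hence
\begin{equation}\label{lazy}
H_\eta(n)\le tH_\mu(n)+\log(tn+1).
\end{equation}
Write $\eta=\varepsilon\upsilon+(1-\varepsilon)\nu$, where $\varepsilon>0$, $\upsilon$ is uniform on $A_0B_0$, and $\nu$ is a symmetric probability measure with $(1-\varepsilon)\nu(\tau)\ge\varepsilon$. Thus each step of the $\eta$-walk is, with probability $\varepsilon$, a \textbf{refresh}. A refresh writes independent uniform letters of $A$ and $B$ at the cursor.

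The \textbf{skeleton} $\mathcal S$ records which steps are refreshes, together with the values of all the other steps. It determines the path of the cursor, which we again denote $S_j$. Given $\mathcal S$, the letters of the refreshes are independent and uniform.

\begin{lemma}\label{passage}
There are $c_0>0$ and an integer $C_0$ with the following property. Suppose the cursor is at $z$, and let $d\ge0$ be an integer. With probability at least $c_0$, one of the next $C_0(d+1)^2$ steps is a refresh at $z+d$, and the steps before it write letters only in $(z-d,z+d)$.
\end{lemma}

\begin{proof}
Let $R$ be the largest length in $\supp\eta$. If $d\le R$, we require $d$ steps equal to $\tau$, followed by a refresh.

If $d>R$, let $\sigma$ be the first time the cursor is at distance at least $d-R$ from $z$. The steps up to $\sigma$ stay inside $(z-d,z+d)$. An increment of the cursor has variance at least $2\varepsilon$, so optional stopping gives $\E\sigma\le d^2/(2\varepsilon)$. By Markov's inequality and symmetry, with probability at least $1/4$ we have $\sigma\le d^2/\varepsilon$ and $S_\sigma\in[z+d-R,z+d)$. We then require $z+d-S_\sigma$ steps equal to $\tau$, followed by a refresh. So $c_0=\varepsilon^{R+1}/4$ works in both cases.
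\end{proof}

\subsection{Entropy in one factor}

\begin{proposition}\label{one-factor}
If $s$ is active and $n\ge k_s^2$, then
\[
H_\eta(n)\ge c\min\{n/k_s,\ \ell_sm_s,\ \ell_s\sqrt n\}.
\]
\end{proposition}

We drop the index $s$ from $k,\ell,m,\G$. Run the $\eta$-walk for $N=\lceil n/k^2\rceil$ \textbf{epochs} of $5C_0k^2$ steps each, and let $U\in K$ be the first component of its final position. The total time is at most $10C_0n$. By subadditivity of entropy, it suffices to prove that
\begin{equation}\label{goal}
H(U)\ge ck\min\{N,\ell\}\ \text{ if }m=2k,\qquad
H(U)\ge ck\min\{N,\ell\sqrt N\}\ \text{ if }m=\infty.
\end{equation}
Let $y$ range over representatives of $\Z/m\Z$. Each letter is seen by at most one of the maps $\pi_{s,y}$. So the variables $\pi_{s,y}(U)$ are independent given $\mathcal S$, and
\begin{equation}\label{sites}
H(U)\ge\sum_yH(\pi_{s,y}(U)\mid\mathcal S).
\end{equation}

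\begin{proof}[Proof of (\ref{goal}) for expander lamps]
Let $z_i$ be the cursor at the start of epoch $i$. Call this epoch good for $y$ if $y$ is congruent to some $x\in[z_i,z_i+k)$ with the following property. The epoch contains a refresh at $x$ and a later refresh at $x+k$, and the steps between them write only in $(x-k,x+k)$. The number $G_y$ of epochs good for $y$ is determined by $\mathcal S$.

In such a stretch of steps, $\pi_{s,y}$ sees a uniform element of $B$, then only elements of $B$, then a uniform element of $A$. So the conditional law of $\pi_{s,y}(U)$ is a convolution of probability measures on $\G$, of which $G_y$ are the uniform measure on $B$ followed by the uniform measure on $A$. By (\ref{gap}), its squared $\ell^2$-norm is at most $|\G|^{-1}+\lambda^{2G_y}$. Its entropy is therefore at least $-\log(|\G|^{-1}+\lambda^{2G_y})$. It is also at least $\log3$ when $G_y\ge1$. With (\ref{size}) and (\ref{sites}), we get
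\[
H(U)\ge c\,\E\sum_y\min\{G_y,\ell\}.
\]

For each of the $k$ possible points $x$, two successive applications of Lemma \ref{passage} show that the required property has probability at least $c_0^2$. Hence
\[
c_0^2kN\le\E\sum_yG_y\le kN.
\]
Put $D=N$ if $m=2k$, and $D=\sqrt N$ if $m=\infty$. We claim that $\E\sum_yG_y^2\le CkND$. In the first case this follows from $G_y\le N$. In the second case, $\sum_yG_y^2$ is at most $k$ times the number of pairs $(i,i')$ with $|z_i-z_{i'}|<k$. The classical bound $\max_z\Pb(S_j=z)\le C/\sqrt j$ gives $\Pb(|z_i-z_{i'}|<k)\le C|i-i'|^{-1/2}$ for $i\ne i'$. The claim follows.

Finally, $G^2\le\min\{G,\ell\}\,(G+G^2/\ell)$ for $G\ge0$. By the Cauchy--Schwarz inequality,
\[
\E\sum_y\min\{G_y,\ell\}\ge\frac{(c_0^2kN)^2}{kN+CkND/\ell}\ge ckN\min\{1,\ell/D\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (\ref{goal}) for metabelian lamps]
Here $m=2k$. Fix $y$. Under $\pi_{s,y}$, the $A$-letters move a point of the cube $E$, and the $B$-letters switch the lamp at that point. Call epoch $i$ good if it contains a refresh at a position congruent to $y$. Let $Y_i\in E$ be the point at the first such refresh. By Lemma \ref{passage}, the number $G$ of good epochs satisfies $\E G\ge c_0N$.

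Let $Z$ be the number of distinct points $Y_i$. Given $\mathcal S$ and all $A$-letters, the lamps at these points are independent and uniform. Therefore
\[
H(\pi_{s,y}(U)\mid\mathcal S)\ge\log2\cdot\E Z.
\]
Let $X$ be the number of ordered pairs of good epochs $(i,i')$ with $Y_i=Y_{i'}$. Then $G^2\le ZX$, so $\E Z\ge(\E G)^2/\E X$.

To bound $\E X$, say that a refresh at $y+k+2ki$ refreshes the coordinate $i$ modulo $w$. Consider two epochs separated by $u\ge1$ others, and let $D$ be the number of coordinates refreshed during those $u$ epochs. Given $\mathcal S$, the pair contributes to $X$ with probability at most $2^{-D}$.

Put $u'=\lfloor u^{1/4}\rfloor$ and $j=\min\{w,u'\}$. As long as fewer than $j$ coordinates have been refreshed, a position corresponding to a new one lies at distance less than $2kj$ to the right of the cursor. By Lemma \ref{passage}, it is refreshed within $j^2$ epochs with conditional probability at least $c_0$. The $u$ epochs contain $j$ disjoint series of $u'$ such trials. If $D<j$, one whole series fails. So $\Pb(D<j)\le j(1-c_0)^{u'}$, and
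\[
\E\,2^{-D}\le2^{-w}+2^{-u'}+u'(1-c_0)^{u'}.
\]
The last two terms are summable in $u$. Hence $\E X\le CN+N^22^{-w}$, and $\E Z\ge c\min\{N,\ell\}$. Summing over the $2k$ values of $y$ in (\ref{sites}) gives (\ref{goal}).
\end{proof}

\subsection{All speed functions}

\begin{theorem}\label{speed}
For lamps of either kind and every admissible $\mu$, we have $L_\mu\simeq_CH_\mu\simeq_C\Phi$.
\end{theorem}

\begin{proof}
For $n\ge64$, apply (\ref{even}) with $r=\sqrt n/4$, and then Proposition \ref{one-factor}. This gives $H_\eta(n)\ge c\sqrt n$. The bound extends to all $n$, since $H_\eta(n)\ge H_\eta(1)>0$. Next, for every $r\ge1$,
\[
H_\eta(n)\ge c\min\{V(r),n/r\}\quad\text{and}\quad H_\eta(n)\ge c\min\{\sqrt n\,h(r),n/r\}.
\]
Indeed, these follow from the previous bound if $r>\sqrt n/4$, or if respectively $V(r)<2$ or $h(r)<2$. Otherwise they follow from (\ref{even}), (\ref{odd}) and Proposition \ref{one-factor}. Lemma \ref{minimax} now gives $H_\eta\ge c\Phi$.

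As $\Phi(n)\ge\sqrt n$, the logarithm in (\ref{lazy}) is negligible for large $n$. For bounded $n$ we use $\Phi(n)\le3n$ and $H_\mu(n)\ge H_\mu(1)>0$. So $H_\mu\ge c\Phi$.

Finally, $\sum_g(2|T|)^{-|g|}\le2$, so Gibbs' inequality gives $H_\mu(n)\le\log(2|T|)L_\mu(n)+\log2$. Also $L_\mu(n)\ge\Pb(W_n\ne e)\ge1-\max\mu>0$. Thus $H_\mu\le CL_\mu$, and Proposition \ref{speed-upper} completes the proof.
\end{proof}

This is the first statement of Theorem \ref{main}. If $V$ is finite, then $\Phi(n)=o(n)$, and the Liouville property follows from the entropy criterion \cite{KV}.

\begin{proof}[Proof of Theorem \ref{solvable} and Corollary \ref{complete}(i)]
Given $f$, take $V$ from Lemma \ref{legendre} with $a=1$, and take $h=1$. Since $V(r)+n/r\ge2\sqrt n$, we have $\Phi\simeq f$. Theorem \ref{speed} with metabelian lamps proves Theorem \ref{solvable}, and hence sufficiency in Corollary \ref{complete}(i).

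Conversely, let $L$ be the speed of an admissible walk on an infinite group. It is subadditive. It satisfies $L(n)\ge c\sqrt n$, by Lee and Peres \cite{LP} in the amenable case and because it is linear otherwise. Let $W_j'$ be an independent copy of $W_j$. For every group element $x$,
\[
L(2j)=\E|(xW_j)^{-1}xW'_j|\le2\E|xW_j|.
\]
Averaging over $x$ with law $\mu^{*(n-j)}$ gives $L(2j)\le2L(n)$ for $j\le n$. So $\max_{j\le n}L(j)\le2L(n)+L(1)$. This maximum is non-decreasing, subadditive and equivalent to $L$.
\end{proof}

\section{Isoperimetry and return probability}\label{sec:iso}

From now on the lamps are expanders. Write $\varphi^g(x)=\varphi(xg)$ and $\|\nabla\varphi\|_p=\max_{g\in T}\|\varphi^g-\varphi\|_p$. The triangle inequality gives $\|\varphi^g-\varphi\|_p\le|g|\,\|\nabla\varphi\|_p$. In the same way, $\mathcal E_p(\varphi)^{1/p}\simeq_C\|\nabla\varphi\|_p$ for admissible $\mu$, with $C$ independent of $p$.

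\subsection{Isoperimetric profiles}

The passage from $p=1$ to general $p$ in the next lemma is Matou\v sek's argument \cite{Ma}.

\begin{lemma}\label{poincare}
Let $\G$ be an expander lamp group, $m\ge1$ an integer, and $Q=\G^m$. Let $\zeta$ be the product of independent uniform elements of $A^m$ and $B^m$. Let $p\ge1$, and let $\varphi:Q\to\mathbb R$ be finitely supported.
\begin{enumerate}
\item[(i)] If $|\supp\varphi|\le|Q|/2$, then $\|\varphi\|_p^p\le(Cp)^p\,\E\|\varphi^\zeta-\varphi\|_p^p$.
\item[(ii)] If $Q$ is finite and $\bar\varphi$ is the mean of $\varphi$, then $\|\varphi-\bar\varphi\|_p^p\le(Cp)^p\,\E\|\varphi^\zeta-\varphi\|_p^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\varphi\mapsto\E\varphi^\zeta$ is a tensor power of $P_AP_B$. By (\ref{gap}), it has norm at most $\lambda$ on the complement of the constants. So a finite set $\Omega$ with $|\Omega|\le|Q|/2$ satisfies $\E|\Omega\cap\Omega\zeta^{-1}|\le\frac{1+\lambda}2|\Omega|$. Equivalently, $\E\|\mathbf 1_\Omega^\zeta-\mathbf 1_\Omega\|_1\ge(1-\lambda)|\Omega|$. Integrate this over the level sets of $|\varphi|^p$ and apply H\"older's inequality:
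\[
(1-\lambda)\|\varphi\|_p^p\le\E\big\||\varphi^\zeta|^p-|\varphi|^p\big\|_1\le2p\,\|\varphi\|_p^{p-1}\,\E\|\varphi^\zeta-\varphi\|_p.
\]
This proves (i). For (ii), let $\kappa$ be a median of $\varphi$. Apply (i) to $(\varphi-\kappa)_\pm$, and use $\|\varphi-\bar\varphi\|_p\le2\|\varphi-\kappa\|_p$.
\end{proof}

For upper bounds we use the test functions of \cite[Section 4]{BZ}. Let $M\ge1$ be an integer such that $K_{[-M,M]}$ is finite, and put
\[
\varphi_M(u\tau^z)=(M-|z|)_+\mathbf 1_{K_{[-M,M]}}(u).
\]
This function is supported on elements of range at most $M$, and it is invariant under right multiplication by $A_0B_0$. Moreover $\|\varphi_M^\tau-\varphi_M\|_p^p=2M|K_{[-M,M]}|$ and $\|\varphi_M\|_p^p\ge M(M/2)^p|K_{[-M,M]}|$. Hence
\begin{equation}\label{test}
\|\nabla\varphi_M\|_p\le\frac4M\|\varphi_M\|_p.
\end{equation}

\begin{proposition}\label{profile}
Let $r\ge2$ and $p\ge1$. Then
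\[
\Lambda_p(v)^{1/p}\le\frac Cr\ \text{ if }\log v\ge CV(r),\qquad
\Lambda_p(v)^{1/p}\ge\frac c{pr}\ \text{ if }\log v\le\frac{V(r)}2.
\]
\end{proposition}

\begin{proof}
For the first bound, take $M=\lfloor r/2\rfloor$. By Corollary \ref{length}(ii), $\varphi_M$ is supported in a ball of radius $CV(r)$. Now use (\ref{test}).

For the second, take $s$ as in (\ref{even}). Let $\pi:\Delta\to\G_s\wr(\Z/m_s\Z)$ be the projection, and let $Q=\G_s^{m_s}$. By (\ref{size}), $|Q|/2\ge e^{k_s\ell_s}\ge v$. Given $\varphi$ with $|\supp\varphi|\le v$, let $\psi(x)$ be the $\ell^p$-norm of $\varphi$ on the fibre $\pi^{-1}(x)$. Then $|\supp\psi|\le v$ and $\|\psi\|_p=\|\varphi\|_p$. Also $\|\psi^{\pi(g)}-\psi\|_p\le\|\varphi^g-\varphi\|_p$ for all $g$.

Every element of $A^{m_s}B^{m_s}$ is the image of an element of length at most $Cm_s\le Cr$. Applying Lemma \ref{poincare}(i) to $\psi$ on each coset of $Q$, we get $\|\varphi\|_p\le Cpr\|\nabla\varphi\|_p$.
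\end{proof}

The second statement of Theorem \ref{main} follows. For its lower bound, take $r=2V^{-1}(2\log v)$. For its upper bound, take $r=\frac12V^{-1}(C^{-1}\log v)$ if this is at least $2$, and use $\Lambda_p\le1$ otherwise.

\subsection{Return probability}

The profile need not be doubling, so we work at one scale at a time. The truncation below is the standard one from the theory of Nash inequalities, see \cite{Co}.

\begin{proof}[Proof of the third statement of Theorem \ref{main}]
Put $\chi(n)=-\log\mu^{*2n}(e)$. This function is non-decreasing, subadditive and positive. Let $P$ be the Markov operator of $\mu$. As $\mu^{*2n}$ is maximal at $e$, Jensen's inequality gives, for finitely supported $\varphi\ge0$ with $\|\varphi\|_2=1$,
\[
(1-\mathcal E_2(\varphi))^{2n}\le\langle P^{2n}\varphi,\varphi\rangle\le\mu^{*2n}(e)\,|\supp\varphi|.
\]
By Proposition \ref{profile}, $\chi(n)\le C(V(r)+n/r^2)$ for $r\ge C$. For smaller $r$, use $\chi(n)\le n\chi(1)$.

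Conversely, put $u_j=\bar\mu^{*j}$ with $\bar\mu=\frac12(\delta_e+\mu)$, and let $v\ge1$. The spectrum of $\frac12(1+P)$ lies in $[0,1]$, so
\[
\|u_j\|_2^2-\|u_{j+1}\|_2^2\ge\tfrac12\mathcal E_2(u_j).
\]
Suppose $\|u_j\|_2^2\ge4/v$. The function $(u_j-1/v)_+$ has at most $v$ points in its support. Its energy is at most $\mathcal E_2(u_j)$, and its squared norm is at least $\|u_j\|_2^2-2/v\ge\frac12\|u_j\|_2^2$. So $\mathcal E_2(u_j)\ge\frac12\Lambda_2(v)\|u_j\|_2^2$. It follows that
\[
\mu^{*2n}(e)\le2\bar\mu^{*2n}(e)=2\|u_n\|_2^2\le2\max\{4/v,\ e^{-n\Lambda_2(v)/4}\}.
\]
The first inequality comes from the even terms in the binomial expansion of $\bar\mu^{*2n}$.

Proposition \ref{profile} now gives $\min\{V(r),n/r^2\}\le C(1+\chi(n))\le C\chi(n)$ for $r\ge2$. For $r<2$, the minimum is at most four times its value at $r=2$. Lemma \ref{minimax} concludes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}(ii) and (iii)]
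On a group of exponential growth, $\Lambda_1(v)\ge c/\log(2v)$ and $\chi(n)\ge cn^{1/3}$, see \cite{CSC}. Applying the first bound to $|\varphi|^p$, as in Lemma \ref{poincare}, gives $\Lambda_p(v)^{1/p}\ge c/(p\log(2v))$. So the conditions are necessary. They are sufficient by Theorem \ref{main} with $h=1$. For (ii), take $V$ from Lemma \ref{legendre} with $a=2$. For (iii), take $V$ from Lemma \ref{inverse}, applied to $\rho(x)=\min\{x,(\lambda(1)/\lambda(x))^{1/p}\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{triples}]
Define $d$ and $b$ by $\frac d{d+2}=\gamma$ and $\frac{2b+1}{2b+2}=\beta$. The hypotheses give $\frac12<\frac d{d+1}\le\beta$ and $0\le b\le d-1$. So Theorem \ref{main}, with $V(r)=r^d$ and $h(r)=r^b$, provides a walk with exponents $(\beta,\beta,\gamma)$. By \cite[Theorem 1.2]{BZ}, for $\frac12<\alpha\le\frac34$ there is a walk with exponents $(\alpha,\frac12,\frac13)$. Each of the three quantities is additive for the product walk on the direct product.
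\end{proof}

\subsection{F\o lner functions}\label{sec:folner}

Let $\partial\Omega=\{x\in\Omega:xT\not\subset\Omega\}$. Let $\Fol(r)$ be the least size of a non-empty finite set with $|\partial\Omega|\le|\Omega|/r$. When all scales are active and periodic, this function can be computed without losing a constant factor on $\log F$.

\begin{theorem}\label{folner}
Let $F:[1,\infty)\to[1,\infty)$ be non-decreasing with $F(1)=1$. There is a residually finite, elementary amenable group with
\[
e^{r/C}F(r/C)\le\Fol(r)\le e^{Cr}F(Cr)\quad\text{for all }r\ge C.
\]
\end{theorem}

\begin{proof}
Let every $j\ge0$ be active, with $m_j=2k_j$ and $\ell_j=1+2^{-j}\log\big(F(2^{j+1})/F(2^j)\big)$.

Let $Q_j$ be the image of $K_{[0,m_j)}$ in $\Delta/N_j$. By Fact \ref{commute}, it is generated by $m_j$ commuting subgroups. These are the images of $\langle B_y,A_{y\pm k_j}\rangle$ for $y\in[0,m_j)$, with the sign chosen so that $y\pm k_j\in[0,m_j)$. By Lemma \ref{copy}, the map $(\pi_{j,y})_{0\le y<m_j}$ identifies $Q_j$ with $\G_j^{m_j}$. The same map embeds $N_{j+1}/N_j$ in $(\G_j')^{m_j}$, and $Q_j'\subset N_{j+1}/N_j$ by Fact \ref{commute}. So $N_{j+1}/N_j=Q_j'\cong(\G_j')^{m_j}$. By (\ref{size}),
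\begin{equation}\label{orders}
2^s-1\le\log|N_s|-\log F(2^s)\le13\cdot2^s.
\end{equation}

If $2M<2^s\le4M$, then $|K_{[-M,M]}|\le12^{2M+1}|N_s|$ by Fact \ref{commute}. In particular $K$ is locally finite. By (\ref{test}) and the co-area formula, some level set $\Omega$ of $\varphi_M$ has $|\partial\Omega|\le8|\Omega|/M$. Taking $M=\lceil8r\rceil$ and using (\ref{orders}) gives the upper bound.

For the lower bound, let $\Omega$ be finite. Let $\psi_j$ be the average of $\mathbf 1_\Omega$ over the cosets of $N_j$. As $N_j$ is normal, this averaging commutes with translations, so $\|\nabla\psi_j\|_1\le2|\partial\Omega|$. View $\psi_j$ as a function on $\Delta/N_j$, and let $\hat\psi_j$ be its average over the left cosets of $Q_j$. Lemma \ref{poincare}(ii) gives $\|\psi_j-\hat\psi_j\|_1\le C2^j|\partial\Omega|$, with norms taken on $\Delta$. Averaging over $N_{j+1}$ fixes $\hat\psi_j$ and sends $\psi_j$ to $\psi_{j+1}$. Hence $\|\psi_j-\psi_{j+1}\|_1\le2\|\psi_j-\hat\psi_j\|_1$. Summing over $j<s$, we get
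\[
\|\mathbf 1_\Omega-\psi_s\|_1\le C2^s|\partial\Omega|.
\]
If $|\Omega|\le|N_s|/2$, then $\psi_s\le1/2$, and the left side is at least $|\Omega|/2$. So $\Fol(r)>|N_s|/2$ whenever $r>2C2^s$, and (\ref{orders}) concludes.
\end{proof}

\section{Compression of embeddings into $L_p$}\label{sec:comp}

In this section $V$ is finite, except in Remark \ref{nonamenable}. We put $q=\max\{p,2\}$.

\subsection{Upper bounds}

We use the Markov convexity of $L_p$, due to Lee, Naor and Peres \cite{LNP}, in the form given in \cite{MN}. For $1<p<\infty$ there is a constant $\Pi_p$ such that, for every Markov chain $(X_t)_{t\in\Z}$ on a countable set and every map $\Psi$ from this set to $L_p$,
\begin{equation}\label{markov}
\sum_{s\ge0}\sum_{t\in\Z}2^{-sq}\,\E\big\|\Psi(X_t)-\Psi(X_t^{(t-2^s)})\big\|^q\le\Pi_p^q\sum_{t\in\Z}\E\|\Psi(X_t)-\Psi(X_{t-1})\|^q.
\end{equation}
Here $X^{(t')}$ agrees with $X$ up to time $t'$, and afterwards evolves independently with the same transition probabilities. The chain used below is modelled on the treatment of lamplighter groups in \cite{LNP}.

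\begin{proposition}\label{comp-upper}
Let $1\le p<\infty$, and let $\Psi:\Delta\to L_p$ be $1$-Lipschitz. Then $\rho_\Psi(V(r)/16)\le Cpr$ for $r\ge2$. If $p>1$, then moreover
\[
\int_2^\infty\left(\frac{\rho_\Psi(V(r)/16)}r\right)^q\frac{dr}r<\infty.
\]
\end{proposition}

\begin{proof}
Let $(\Omega_i)$ be a right F\o lner sequence, and put
\[
d_i(g,g')^p=|\Omega_i|^{-1}\sum_{x\in\Omega_i}\|\Psi(xg)-\Psi(xg')\|^p.
\]
Along a subsequence, $d_i$ converges pointwise to a left invariant pseudometric $d$, with $\rho_\Psi(|g|)\le d(e,g)\le|g|$. Each $d_i$ is induced by a map to $L_p$. So $d$ satisfies every inequality between finitely many distances that is used below. Note also that, for a finite subgroup $\Sigma$,
\begin{equation}\label{mean}
\max_{g\in\Sigma}d(e,g)\le\frac2{|\Sigma|}\sum_{x\in\Sigma}d(e,x).
\end{equation}

Put $\delta_s=\max\{d(e,g):g\in A_{k_s}\}$ for every $s\ge0$, so that $\delta_s\le2k_s+1$. Given $r\ge2$, take $s$ as in (\ref{even}). Lemma \ref{poincare}(ii) with $m=1$ extends to $L_p$-valued functions by integration. Apply it to the subgroup $\widetilde\G_s$ of Lemma \ref{copy}. With (\ref{mean}), it shows that $d(e,g)\le Cp(1+\delta_s)$ on this subgroup. Since $\widetilde\G_s$ contains an element of length at least $V(r)/16$,
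\begin{equation}\label{delta}
\rho_\Psi(V(r)/16)\le Cp\max\{1+\delta_s:k_s<4r\}.
\end{equation}
This proves the first claim.

Now let $p>1$. Put $X_t=e$ for $t\le0$ and $X_t=X_{t-1}a^{(t)}\tau^{-1}$ for $1\le t\le N$, with $a^{(t)}$ independent and uniform in $A_0$. Put $X_t=X_N$ for $t>N$. For $k_s\le t\le N$, the element $X_t^{-1}X_t^{(t-k_s)}$ is uniform in the subgroup $A_1\cdots A_{k_s}$. By (\ref{markov}) and (\ref{mean}),
\[
\sum_{s:\,k_s\le N}(N-k_s)\Big(\frac{\delta_s}{2k_s}\Big)^q\le(2\Pi_p)^qN.
\]
Letting $N\to\infty$, we get $\sum_s(\delta_s/k_s)^q<\infty$. By (\ref{delta}), the integral in the statement is at most
\[
(Cp)^q\sum_s(1+\delta_s)^q\int_{k_s/4}^\infty r^{-q-1}\,dr<\infty.\qedhere
\]
\end{proof}

Taking $r=2V^{-1}(16x)$ gives
\begin{equation}\label{gap-upper}
\rho_\Psi(x)\le Cp\,V^{-1}(16x)\quad\text{for all }p\ge1.
\end{equation}
We have proved the upper bound in the fourth statement of Theorem \ref{main}, and necessity in the fifth.

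\subsection{Embeddings into $L_p$ for $p>1$}

The following cocycle is Tessera's \cite{Te}, as adapted to diagonal products in \cite{BZ}.

\begin{proof}[Proof of sufficiency in the fifth statement of Theorem \ref{main}]
Put $\theta_j=\theta(c'V(2^{j+3}))$. Convergence of the integral implies $\sum_j(\theta_j/2^j)^q<\infty$. Define a cocycle with values in an $\ell^q$-sum of copies of $\ell^q(\Delta)$ by
\[
\Psi(g)=\theta_0(\mathbf 1_{\{e\}}^g-\mathbf 1_{\{e\}})\oplus\bigoplus_{j\ge1}\theta_j\,\frac{\varphi_{2^j}^g-\varphi_{2^j}}{\|\varphi_{2^j}\|_q}.
\]
It is Lipschitz by (\ref{test}). Let $g\ne e$, and let $j\ge0$ be least with $\Range(g)\le2^{j+2}$. If $j=0$, the first summand gives $\|\Psi(g)\|\ge\theta_0$. If $j\ge1$, then $\Range(g)>2^{j+1}$. So $\varphi_{2^j}$ and $\varphi_{2^j}^g$ have disjoint supports, and $\|\Psi(g)\|\ge\theta_j$.

In both cases $|g|\le CV(2^{j+3})$ by Corollary \ref{length}(ii). Hence $\|\Psi(g)\|\ge\theta(c'|g|/C)$. Finally, $\ell^q$ embeds isometrically in $L_p$.
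\end{proof}

\subsection{An optimal embedding into $L_1$}

In the preceding embedding, the scales contribute separately to the Lipschitz constant. In $L_1$, a single family of cuts can serve all scales at once. The construction below is a discrete form of the diffusion of monotone cuts introduced by Cheeger and Kleiner \cite{CK} to embed spaces of Lipschitz dimension one.

\begin{proposition}\label{cuts}
There is a $1$-Lipschitz map $\Psi:\Delta\to L_1$ such that, for $g\ne g'$,
\[
\max\{1,\Range(g^{-1}g')\}\le128\,\|\Psi(g)-\Psi(g')\|.
\]
\end{proposition}

\begin{proof}
Fix $S\ge1$, and put $I(j,x)=[x-4^j,x+4^j]$. Take independent uniform signs $\xi(j,x,D)$, indexed by $1\le j\le S$, $x\in\Z$ and $D\in K/K_{I(j,x)}$. Let $\mathbf m$ be the product of their law with the counting measure of a variable $t\in\Z$. For $u\in K$, define
\[
t_S(u)=t,\qquad t_{j-1}(u)=t_j(u)+\tfrac12\,4^j\,\xi\big(j,\ t_j(u),\ uK_{I(j,t_j(u))}\big).
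\]
Then $|t_0(u)-t_j(u)|<4^j$ for all $j\ge0$. Given $t$ and $u$, the signs read by $u$ are independent and uniform, because the index read at each level is determined by the higher levels. Hence each $t_j(u)$ is distributed according to counting measure. Also, the conditional law of $t_0(u)-t$ given $t$ depends neither on $t$ nor on $u$.

Consider the cut $\Omega=\{u\tau^z:z\le t_0(u)\}$, and the pseudometric
\[
d_S(g,g')=\int|\mathbf 1_\Omega(g)-\mathbf 1_\Omega(g')|\,d\mathbf m.
\]

\emph{Upper bound.} Clearly $d_S(u\tau^z,u\tau^{z'})=|z-z'|$. Now let $u'\in uA_zB_z$. If $t_j(u)=t_j(u')$ and $z\in I(j,t_j(u))$, then $u$ and $u'$ read the same sign at level $j$. So either $t_0(u)=t_0(u')$, or there is $j$ with $t_j(u)=t_j(u')$ and $z\notin I(j,t_j(u))$. In the second case, $t_0(u)$ and $t_0(u')$ lie on the same side of $z$. In both cases, $\Omega$ does not separate $u\tau^z$ from $u'\tau^z$. Thus $d_S$ is at most the word metric.

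\emph{Lower bound.} Let $g=u\tau^z$ and $g'=u'\tau^{z'}$. The laws of $t_0(u)-t$ and $t_0(u')-t$ agree, so $\int(\mathbf 1_\Omega(g)-\mathbf 1_\Omega(g'))\,d\mathbf m=z'-z$. Hence
\begin{equation}\label{horizontal}
|z-z'|\le d_S(g,g')\quad\text{and}\quad d_S(u\tau^z,u'\tau^z)\le2d_S(g,g').
\end{equation}
Let $1\le j\le S$. We claim that
\begin{equation}\label{vertical}
u^{-1}u'\notin K_{[z-2\cdot4^j,\,z+2\cdot4^j]}\ \Longrightarrow\ d_S(u\tau^z,u'\tau^z)\ge4^{j-1}.
\end{equation}
The event $|t_j(u)-z|\le4^{j-1}$ has measure at least $2\cdot4^{j-1}$. It depends only on $t$ and the signs of levels above $j$; fix these. On this event, $I(j,t_j(u))\subset[z-2\cdot4^j,z+2\cdot4^j]$. So the sign read by $u$ at level $j$ is not read by $u'$. If that sign is $+1$ then $t_0(u)>z$, and if it is $-1$ then $t_0(u)<z$. Therefore $\Omega$ separates $u\tau^z$ from $u'\tau^z$ with conditional probability $1/2$. This proves (\ref{vertical}).

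Let $d$ be a pointwise limit of a subsequence of $(d_S)$. Such a limit is again induced by a map to $L_1$, see \cite[Chapters 3 and 4]{DL}. Let $j\ge1$ be least with $4^{j-1}>2d(g,g')$. By (\ref{horizontal}) and (\ref{vertical}), the element $g^{-1}g'=\tau^{-z}u^{-1}u'\tau^{z'}$ has range at most $2\cdot4^j\le\max\{8,64\,d(g,g')\}$. So any map inducing the metric $\frac12(d(g,g')+\mathbf 1_{\{g\ne g'\}})$ has the required properties.
\end{proof}

By Corollary \ref{length}(ii), this map satisfies $|g^{-1}g'|\le CV(256\|\Psi(g)-\Psi(g')\|)$ for $g\ne g'$. Hence $\rho_\Psi(x)\ge V^{-1}(x/C)/256$. This completes the proof of Theorem \ref{main}.

\begin{remark}\label{nonamenable}
If $V$ takes the value $\infty$, then $\Delta$ contains $SL_3(\F_2[X])$ by (\ref{even}) and Lemma \ref{copy}. Every affine isometric action of this lattice on $L_p$, $1<p<\infty$, has a fixed point \cite[Theorem B]{BFGM}. So, as in \cite{BZ}, every equivariant map from $\Delta$ to such a space has bounded compression.
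\end{remark}

\section{Remarks and open problems}\label{sec:problems}

For entropy, our solution is complete only above $\sqrt n$. Every entropy function is non-decreasing and subadditive, and Theorem \ref{solvable} realizes all such functions in that range. Among groups of exponential growth, what remains is the conjectured lower bound $H_\mu(n)\ge c\sqrt n$, see \cite{Go}.

Theorem \ref{folner} gives a sufficient condition only, if F\o lner functions are compared up to constant factors on the function and on the variable.

\begin{problem}
In this sense, is the F\o lner function of every amenable group of exponential growth of the form $e^rF(r)$, with $F$ non-decreasing?
\end{problem}

The range of speeds that Theorem \ref{main} allows for a given $V$ is not the full range. For instance, $(\Z/2\Z)\wr\Z^3$ has the profile of $V(r)=r^3$ and linear speed. We do not know whether the lower end of our range is optimal.

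\begin{problem}
Does every admissible walk on an amenable group of exponential growth satisfy $L_\mu(n)\ge c\inf_{r\ge1}\{\log\Fol(r)+n/r\}$?
\end{problem}

Finally, our groups are neither torsion-free nor simple, so they do not address \cite[Problem 9.1]{BZ}.

\appendix

\section{From prescribed functions to parameters}\label{app}

\begin{lemma}\label{minimax}
Let $G:[1,\infty)\to[0,\infty]$, and let $a,n,M>0$. If $\min\{G(r),n/r^a\}\le M$ for all $r\ge1$, then $\inf_{r\ge1}\{G(r)+n/r^a\}\le3M+G(1)$.
\end{lemma}

\begin{proof}
If $n<2M$, take $r=1$. Otherwise take $r$ with $n/r^a=2M$, so that $G(r)\le M$.
\end{proof}

\begin{lemma}\label{legendre}
Let $a\in\{1,2\}$, and let $f$ be a non-decreasing subadditive function on $\N$ with $f(n)\ge n^{1/(1+a)}$. There is a non-decreasing $V:[1,\infty)\to[1,\infty]$, with $V(1)=1$ and $V(r)\ge r$, such that $\inf_{r\ge1}\{V(r)+n/r^a\}\simeq f(n)$.
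\end{lemma}

\begin{proof}
Replacing $f$ by $\max\{f(n)/f(1),n^{1/(1+a)}\}$, we may assume that $f(1)=1$. Then $f(n)\le n$. Put
\[
V(r)=\max\Big\{r,\ \sup_{j\ge1}\big(f(j)-j/r^a\big)\Big\}.
\]
Clearly $V(1)=1$ and $V(r)+n/r^a\ge f(n)$. Given $n$, choose $r$ with $r^a=n/f(n)$. Then $1\le r\le f(n)$. For all $j$, we have $f(j)\le\lceil j/n\rceil f(n)\le f(n)+j/r^a$. So $V(r)+n/r^a\le2f(n)$.
\end{proof}

\begin{lemma}\label{inverse}
Let $\rho$ be non-decreasing on $[1,\infty)$, with $1\le\rho(x)\le x$. Put $V(r)=\inf\{x\ge1:\rho(x)\ge r\}$, where $\inf\emptyset=\infty$. Then $V$ is non-decreasing, $V(1)=1$ and $V(r)\ge r$. Moreover $\rho(x/2)\le V^{-1}(x)\le\rho(x)$ for $x\ge2$.
\end{lemma}

\begin{proof}
The first assertions are clear. If $r>\rho(x)$, then $V(r)\ge x$. If $r\le\rho(x/2)$, then $V(r)<x$.
\end{proof}

\begin{remark}\label{recover}
We explain how to recover \cite[Theorem 1.1]{BZ}. Let $f(1)=1$, with $f(x)$ and $\rho(x)=x/f(x)$ non-decreasing. Take $V$ from Lemma \ref{inverse}, so that $V^{-1}\simeq\rho$. The function $\rho$ is continuous, so $\rho(V(r))=r$ whenever $V(r)$ is finite. Hence $h(r)=V(r)/r$ equals $f(V(r))$ there, and it is non-decreasing.

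For $x=V(r)<\infty$, we have
\[
\sqrt n\,h(r)+n/r=\sqrt nf(x)(1+\sqrt n/x)\ge\sqrt nf(\sqrt n).
\]
The choice $r=\rho(\sqrt n)$ gives $\Phi(n)\le3\sqrt nf(\sqrt n)$. So speed and entropy are $\sqrt nf(\sqrt n)$. The isoperimetric profile is $\rho(\log v)^{-p}$.

For the return probability, define $w$ by $n=\int_1^w\rho(x)^2dx$. The choice $r=\rho(w)$ gives $V(r)+n/r^2\le2w$. On the other hand, $V(r)\le w/2$ implies $n\ge r^2w/2$. So $-\log\mu^{*2n}(e)\simeq w$.

If $\rho$ is unbounded, the compression gap of \cite{BZ} follows, up to the values of the constants, from (\ref{gap-upper}) and the last two statements of Theorem \ref{main}. If $\rho$ is bounded, the equivariant compression is bounded by Remark \ref{nonamenable}; in this case we have not tracked the constants.
\end{remark}

\end{document}
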